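# Uniform exponential growth for groups acting on buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated group acting on a building of arbitrary type and finite rank. We prove that either a finite index subgroup of $\Gamma$ stabilizes a flat, or the growth rates of $\Gamma$ with respect to all finite generating sets are bounded away from $1$ by a constant depending only on the type. In particular, finitely generated subgroups of Kac–Moody groups over finite fields are virtually abelian or have uniform exponential growth. For actions with stabilizers of bounded order we obtain uniform non-amenability. The proof combines the boundedness of Lusztig's $a$-function with Gromov's overlap theorem.

## §1. Introduction.

Background on uniform growth and uniform non-amenability can be found in the survey [17] and the paper [3]. Let $\Gamma$ be generated by a finite set $S$, which we always take to be symmetric and to contain $1$. Put
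$$\omega(S)=\lim_{n\to\infty}|S^n|^{1/n},\qquad \mathrm{Fol}(S)=\inf_F\ \max_{g\in S}\frac{|gF\setminus F|}{|F|},$$
where $F$ runs over the non-empty finite subsets of $\Gamma$. Taking $F=S^n$ gives $\omega(S)\ge 1+\mathrm{Fol}(S)$. The group has *uniform exponential growth* if $\inf_S\omega(S)>1$, and is *uniformly non-amenable* if $\inf_S \mathrm{Fol}(S)>0$. Exponential growth need not be uniform [25], even for acylindrically hyperbolic groups [23]. Whether it must be uniform for CAT(0) groups is a well known problem.

Positive answers are known for hyperbolic groups [20], linear groups [14], [5], and discrete groups in pinched negative curvature [4]. There are also results for actions on trees and hyperbolic spaces [8], [6], on square complexes and certain cube complexes [19], [16], and for hierarchically hyperbolic groups [1]. These cover some buildings, but not buildings of general type. For example, many Kac–Moody groups over finite fields are infinite simple Kazhdan groups [10], and their buildings typically contain flat planes. Such groups are neither linear nor acylindrically hyperbolic, and they fix a point in every finite dimensional CAT(0) cube complex on which they act.

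Here we settle the problem for all buildings of finite rank. We show that a finitely generated group acting on such a building either virtually stabilizes a flat or satisfies $\omega(S)\ge\omega_0$ for all $S$, where $\omega_0>1$ depends only on the Coxeter system. The building need not be locally finite, and the action need not be proper or faithful. It follows that every Kac–Moody group over a finite field with infinite Weyl group has uniform exponential growth. So does each of its finitely generated subgroups which is not virtually abelian, with a bound independent of the subgroup and of the field. For a group acting properly and cocompactly on a building, we show that every finitely generated subgroup is virtually abelian or uniformly non-amenable. Our argument does not extend to arbitrary CAT(0) groups.

Section 2 recalls what we need about buildings and states the two theorems on which the proof depends, due to Chen and Hu and to Gromov. Section 3 studies a class of combinatorial geodesics and the automorphisms which translate them. In Section 4 we prove that a geodesic simplex is covered by boundedly many apartments, and use this to produce short translations from a Følner set. Section 5 contains the main theorem.

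## §2. Review of buildings.

Throughout, $(W,I)$ is a Coxeter system with $I$ finite and $W$ infinite, and $\Sigma$ is its Coxeter complex. A *constant* depends only on $(W,I)$. Let $\Delta$ be a building of type $(W,I)$, with its complete apartment system and Weyl distance $\delta$. We identify the chambers of $\Sigma$ with $W$. We identify any given apartment with $\Sigma$ by a type-preserving isomorphism, which is unique up to $W$. The following facts are in [2, Chapters 4 and 5].

(A) Any two apartments are related by a type-preserving isomorphism fixing their intersection. Hence, if $A$ is an apartment and $g$ a type-preserving automorphism, some element of $W$ agrees with $g$ on $A\cap g^{-1}A$.

(B) A set of chambers which is $\delta$-isometric to a subset of $W$ lies in an apartment.

(C) For a chamber $C$, the map $C'\mapsto\delta(C,C')$ defines the *retraction* $\rho_C:\Delta\to\Sigma$. It is an isomorphism on each apartment containing $C$.

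(D) An apartment containing a simplex $x$ and a chamber $C$ contains the chamber $\mathrm{proj}_xC$. This chamber is on the same side as $x$ of each wall missing $x$, and on the same side as $C$ of each wall through $x$.

A *facet* is a simplex of $\Delta$ whose residue has spherical type. The stabilizer in $W$ of a facet of $\Sigma$ is finite. Each wall $H$ of $\Sigma$ gives a facet $x$ a sign $\mathrm{sgn}_H(x)\in\{-1,0,1\}$. For facets $x,y$ of $\Delta$, choose an apartment containing both and put
$$d(x,y)=\sum_H|\mathrm{sgn}_H(x)-\mathrm{sgn}_H(y)|.$$
This is twice the root-distance of Caprace and Lécureux. By [9, Proposition 1.2] it is a metric, retractions do not increase it, and the finite set
$$[x,y]=\{z: d(x,z)+d(z,y)=d(x,y)\}$$
lies in every apartment containing $x$ and $y$.

Next we recall the trees of Dranishnikov and Januszkiewicz [13]. Fix a torsion-free normal subgroup $W_0$ of finite index $e$ in $W$. It has finitely many orbits on walls, which we call *classes* and number $1,\dots,r$. Distinct walls of one class share no facet, since otherwise the product of their reflections would be a non-trivial torsion element of $W_0$. So class $i$ has a dual tree $T_i$, whose vertices are the walls of the class and the regions which they cut out. Sending a facet to the wall or region containing it gives a map $\pi_i$ to $T_i$. If $d_i(x,y)$ is the distance from $\pi_ix$ to $\pi_iy$, then
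$$d=d_1+\dots+d_r .$$
In particular, a facet of $\Sigma$ is determined by its images in the trees, and $z\in[x,y]$ if and only if $\pi_iz$ lies between $\pi_ix$ and $\pi_iy$ for all $i$.

The group $W$ permutes the trees, and $W_0$ preserves each of them. Let $v(x,y)$ be the list of the numbers $d_i(x,y)$ in decreasing order, and $\sigma(x,y)$ the number of its non-zero entries. By (A) these are well defined for facets of $\Delta$, and are invariant under type-preserving automorphisms. Applying $\rho_C$ with $x$ a face of $C$, we get
$$\|v(x,y)-v(x,y')\|_1\le d(y,y').\tag{2.1}$$

Let $X$ be the Davis realization of $\Delta$. It is the subcomplex of the barycentric subdivision spanned by the barycentres of facets. It has dimension less than $|I|$ and carries a complete CAT(0) metric in which apartments are convex [12]. A *flat* is an isometric copy in $X$ of a Euclidean space, possibly a point. The *carrier* of a point of $X$ is the smallest simplex of $\Delta$ containing it, and is a facet. Open and closed half-apartments are convex, so all signs vary monotonically along a geodesic. Thus if the ends of a geodesic have carriers $x$ and $y$, all its points have carriers in $[x,y]$ (compare the proof of [9, Lemma 1.3]).

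Chen and Hu proved that Lusztig's $a$-function is bounded. We use their result in the following form [11, Theorems 1.4 and 1.5]. The optimal constant has since been found by Hu and Xue [18].

**Theorem** (Chen–Hu). *There is a constant $\nu$ with the following property. Let $s_1\cdots s_k$ be a reduced word and $u_0,\dots,u_k\in W$. Suppose that for each $j$, either $u_j=u_{j-1}s_j$, or $u_j=u_{j-1}$ and $u_{j-1}s_j$ is shorter than $u_{j-1}$. Then the second case occurs at most $\nu$ times.*

The other result is the topological overlap theorem [15]; see also [22].

**Theorem** (Gromov). *For each $p$ there is $\gamma_p\in(0,1]$ such that, for every continuous map to $\mathbb R^p$ from a simplex with more than $p$ vertices, some point lies in the images of a proportion at least $\gamma_p$ of the $p$-dimensional faces.*

## §3. Straight sequences.

In this section all automorphisms are type-preserving.

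**Lemma 1.** *If $\rho$ is a retraction and $d(\rho x,\rho y)=d(x,y)$, then $v(\rho x,\rho y)=v(x,y)$.*

**Proof.** Let $m(x,y)$ be the greatest gallery distance from a chamber containing $x$ to a chamber containing $y$. By (A) it can be computed in any apartment containing $x$ and $y$. In such an apartment, take a chamber $C\supseteq y$. Let $C_1$ be opposite $\mathrm{proj}_xC$ in the residue of $x$, and let $C_2$ be opposite $\mathrm{proj}_yC_1$ in the residue of $y$. Then $C_1$ and $C_2$ are separated by every wall except those having $x$ and $y$ strictly on the same side. Hence
$$2m(x,y)=d(x,y)+n(x)+n(y),$$
where $n(x)$ is the number of walls through $x$. So the hypothesis gives $m(\rho x,\rho y)=m(x,y)$.

Choose chambers containing $\rho x$ and $\rho y$ at this distance, and lift them to chambers containing $x$ and $y$. The lifts are at least as far apart, hence exactly as far. So $\rho$ carries a minimal gallery between the lifts to a minimal gallery of the same type, and preserves their Weyl distance. The lemma follows. ∎

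A sequence $(x_j)$ of at least three facets is *straight* if $x_k\in[x_j,x_l]$ whenever $j<k<l$, and $\sigma(x_j,x_k)$ is the same positive number for all $j\ne k$. We call this number its *width*. A finite straight sequence lies in an apartment. In $\Sigma$, straightness means that there is a non-empty set $J$ of classes, the *support*, such that:

- for $i\in J$, the vertices $\pi_ix_j$ are distinct and occur in order along a geodesic;
- for $i\notin J$, they coincide.

**Lemma 2.** (a) *If a retraction preserves the distances between consecutive terms of a sequence, and the image is straight, then the sequence is straight.*

(b) *A sequence is straight if every three consecutive terms are.*

**Proof.** In (a), the triangle inequality shows that the retraction preserves all distances between terms, and Lemma 1 applies.

For (b), suppose inductively that $x_0,\dots,x_{n-1}$ is straight. Choose an apartment containing $x_{n-2},x_{n-1},x_n$, and in it a chamber $C\supseteq x_{n-1}$. An apartment containing $C$ and $x_0$ contains $x_0,\dots,x_{n-1}$. So $\rho_C$ maps both of these sequences to straight sequences, and their supports agree. A path without backtracking in a tree is a geodesic, so the image of $x_0,\dots,x_n$ is straight. Now use (a). ∎

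A *line* is a straight sequence $(x_k)_{k\in\mathbb Z}$, and its *hull* is $\bigcup_{k>0}[x_{-k},x_k]$. An automorphism $t$ is a *translation at* the facet $o$ if $(t^{-1}o,o,to)$ is straight. By Lemma 2, $(t^ko)$ is then a line, the *axis* of $t$. The non-zero powers of $t$ are translations at $o$ whose axes have the same width and hull. Translations are close relatives of the straight elements of Coxeter groups [21].

**Lemma 3.** *If $t,t'$ are translations at $o$ and $t^e,t'^e$ are conjugate, then $v(o,t^eo)=v(o,t'^eo)$.*

**Proof.** The facets $o,to,\dots,t^{ek}o$ lie in an apartment, and by (A) some $w\in W$ moves each of them to the next. Since $w^e\in W_0$ preserves every $d_i$, we get $v(o,t^{ek}o)=k\,v(o,t^eo)$. The same holds for $t'$. If $t'^e=ht^eh^{-1}$, then $v(o,t^{ek}o)=v(ho,t'^{ek}ho)$. By (2.1) this differs from $v(o,t'^{ek}o)$ by at most $2d(o,ho)$. Divide by $k$ and let $k\to\infty$. ∎

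The next lemma is a form of the ping-pong argument for semigroups used in [8] and [19].

**Lemma 4.** *Let $a,b$ be translations at $o$ with $ao=bo$ and $a^{-1}o=b^{-1}o$. Then either $a^ko=b^ko$ for all $k\ge0$, or $a$ and $b$ freely generate a free semigroup.*

**Proof.** To a positive word $g_1\cdots g_n$ in $a,b$ associate the sequence $x_k=g_1\cdots g_ko$, $0\le k\le n$. Any three consecutive terms form a translate of $(a^{-1}o,o,ao)$. By Lemma 2, $d(o,x_n)=n\,d(o,ao)$ and the sequence lies in $[o,x_n]$.

We claim that two words representing the same element have the same sequence. They have the same length, and their sequences $(x_k)$, $(x'_k)$ lie in one apartment and agree for $k=0,1$. Suppose that they agree up to $k\geq1$. By (A), some $w\in W$ fixes $x_{k-1}$ and $x_k$ and sends $x_{k+1}$ to $x'_{k+1}$. An intersection of parabolic subgroups is parabolic, so $w$ is a product of reflections in walls containing both $x_{k-1}$ and $x_k$. The class of such a wall is not in the support, so the wall contains $x_{k+1}$ too. Hence $x_{k+1}=x'_{k+1}$, proving the claim.

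Now suppose that the first alternative fails. Let $k$ be least such that two words of length $k$ send $o$ to different facets. All words of length $k-1$ send $o$ to one facet $y$, and $ay\ne by$. A non-trivial relation between positive words gives, after cancellation, a relation $au=bu'$. Multiplying on the right by $a^k$, we may assume that both sides have length at least $k$. The $k$-th terms of their sequences are then $ay$ and $by$, contrary to the claim. ∎

Two lines $(x_k)$ and $(y_k)$ are *parallel* if $d(x_k,y_k)$ is bounded.

**Lemma 5.** *Let $(x_k)$ and $(y_k)$ be parallel lines of width $s$ with different hulls. Then for each $j$ we have $\sigma(x_j,y_k)>s$ for all but at most $r$ values of $k$.*

**Proof.** Let $D$ bound $d(x_k,y_k)$. Take $n>D$ and $m>n+D$. We first show that $x_j,y_j\in[x_{-m},y_m]$ for $|j|\le n$.

Choose an apartment containing $x_{-m},\dots,x_m$ and in it a chamber $C\supseteq x_j$. Write $\rho=\rho_C$. For $i$ in the support, $\pi_i\rho x_m$ is more than $D$ from $\pi_i\rho x_j$ and within $D$ of $\pi_i\rho y_m$. So $\pi_i\rho x_j$ lies between $\pi_i\rho x_{-m}$ and $\pi_i\rho y_m$. For other $i$ this is trivially true. Therefore
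$$d(x_{-m},y_m)\ge d(\rho x_{-m},\rho y_m)=d(x_{-m},x_j)+d(x_j,y_m),$$
as required. The argument for $y_j$ is symmetric.

Now work in an apartment containing $[x_{-m},y_m]$, and consider the terms of the two lines with index between $-n$ and $n$. In each tree their images lie on one segment. Since $n>D$, the two sequences have the same support $J$. For $i\notin J$, the number $d_i(x_j,y_k)$ does not depend on $j$ and $k$.

*Case 1: this number is zero for all $i\notin J$.* Comparing positions on the segments, we see that $y_k\in[x_{-n},x_n]$ and $x_k\in[y_{-n},y_n]$ for $|k|\le n-D$. For such $k$, it follows that $[y_{-k},y_k]\subseteq[x_{-n},x_n]$ and $[x_{-k},x_k]\subseteq[y_{-n},y_n]$.

*Case 2: it is non-zero for some $i\notin J$.* Fix $j$. For each $i\in J$ there is at most one $k$ with $d_i(x_j,y_k)=0$. So $\sigma(x_j,y_k)>s$ for all but at most $r$ values of $k$ between $-n$ and $n$.

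Since the hulls differ, Case 1 occurs for only finitely many $n$. The lemma follows from Case 2. ∎

**Lemma 6.** *A group $G$ of automorphisms preserving the hull $P$ of a line $(x_k)$ stabilizes a flat, and acts on it through a virtually abelian group.*

**Proof.** Let $Y_k\subseteq X$ be the intersection of all apartments containing $x_{-k}$ and $x_k$. These sets increase, and their union $Y$ is a convex subcomplex. Every finite subset of $P$ lies in some $[x_{-k},x_k]$, so $Y$ is $G$-invariant.

Choose apartments $A_k\supseteq Y_k$. By (A) we can identify them successively with $\Sigma$ so that the identifications of $A_k$ and $A_{k+1}$ agree on $Y_k$. This embeds $Y$ as a convex subcomplex of the Davis realization of $\Sigma$. Again by (A), each $g\in G$ agrees on $Y_k$ with an element of $W$. Only finitely many elements of $W$ send $x_0$ to $gx_0$, so one of them works for all $k$. Thus $G$ acts on $Y$ as some subgroup $\Lambda\le W$ does.

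The convex hull of $\pi_iP$ in $T_i$ is a vertex or a bi-infinite geodesic, and $\Lambda\cap W_0$ preserves it. A finite index subgroup of $\Lambda\cap W_0$ acts on all of these by translations, and so maps to $\mathbb Z^r$. The kernel fixes $x_0$ and is torsion-free, hence is trivial. So $\Lambda$ is finitely generated and virtually abelian. It acts properly and semisimply on $Y$, and the flat torus theorem [7, II.7.2] gives an invariant flat. ∎

## §4. Narrow sets.

A finite set of facets is *narrow* if it lies in an apartment and its image in each $T_i$ lies on a segment. By (A) this does not depend on the apartment. Applying the Erdős–Szekeres theorem once for each tree gives the following.

(∗) Given $n$, every narrow set which is large enough in terms of $n$ and $r$ contains distinct facets $y_1,\dots,y_n$ whose images in each tree are weakly monotone along the segment.

For such a sequence, $\mathrm{sgn}_H(y_j)$ is monotone in $j$ for every wall $H$.

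**Lemma 7.** *There is a constant $K$ such that, for every narrow set $E$ and chamber $C$, the set $E$ is covered by at most $K$ apartments containing $C$.*

**Proof.** Identify an apartment $A\supseteq E$ with $\Sigma$. For a chamber $C'$ of $A$, define $w(C')\in W$ by $\delta(C,C')=w(C')\,C'$. By (B), the chambers on which $w$ takes a given value lie in a common apartment with $C$.

Let $C_0,\dots,C_k$ be a minimal gallery in $A$. By the axioms for $\delta$, the elements $u_j=\delta(C,C_j)$ satisfy the hypothesis of the Chen–Hu theorem. Moreover $w(C_j)=w(C_{j-1})$ unless $u_j=u_{j-1}$. So $w$ takes at most $\nu+1$ values along any minimal gallery.

For $y\in E$, let $W_y$ be the set of values of $w$ on the chambers of $A$ containing $y$. Its size is at most the largest order of a finite parabolic subgroup. Choose a maximal subset $E'\subseteq E$ for which the sets $W_y$ are pairwise disjoint.

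Suppose that $E'$ contains a sequence $y_1,\dots,y_{\nu+2}$ as in (∗). Choose a chamber $C_1\supseteq y_1$ of $A$ and put $C_{j+1}=\mathrm{proj}_{y_{j+1}}C_j$. By (D), each sign changes at most once along $C_1,\dots,C_{\nu+2}$, so these chambers lie on a minimal gallery. But $w$ takes $\nu+2$ different values on them, a contradiction.

Hence $|E'|$ is bounded by a constant, and so is the size of $\bigcup_{y\in E'}W_y$. By maximality this union meets $W_y$ for every $y\in E$. The apartments corresponding to its elements cover $E$. ∎

For a facet $x$ and a set $E$ of facets, put $x*E=\bigcup_{y\in E}[x,y]$.

**Theorem 1.** *For any facets $x_0,\dots,x_p$, the set $x_0*(x_1*(\cdots*\{x_p\}))$ is a union of at most $(2^rK)^p$ narrow sets. In particular, a $p$-simplex in $X$ formed by iterated geodesic coning is covered by $(2^rK)^p$ apartments.*

**Proof.** By induction it suffices to show that $x*E$ is a union of $2^rK$ narrow sets when $E$ is narrow. Lemma 7 splits $E$ into $K$ narrow sets $E'$, each in an apartment with $x$. That apartment contains $x*E'$. The image of $x*E'$ in each tree lies in a tripod, which is a union of two segments. So $x*E'$ is a union of $2^r$ narrow sets. The last statement follows from the description of carriers along geodesics in Section 2. ∎

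Now fix the constants
$$p=2|I|,\qquad \eta=\frac{\gamma_p}{2(p+1)},\qquad \kappa=\frac{\gamma_p}{2\,(p+1)!\,(2^rK)^p}.$$
Let a group $\Gamma$ act on $\Delta$. Call $U\subseteq\Gamma$ *tame at* the facet $o$ if every finite family $(g_j)$ in $U$, repetitions allowed, has a subfamily of relative size at least $\kappa$ for which the facets $g_jo$ form a narrow set.

**Lemma 8.** *Let $F\subseteq\Gamma$ be finite, with $|F|>p$. Then $U=\{g:|gF\setminus F|\le\eta|F|\}$ is tame at some facet.*

**Proof.** Fix $\xi\in X$, with carrier $x$. For a $(p+1)$-element set $B\subseteq\Gamma$, let $Z(B)$ be the union of the sets $g_0x*(g_1x*(\cdots*\{g_px\}))$ over all orderings $g_0,\dots,g_p$ of $B$. Then $Z(gB)=gZ(B)$. By Theorem 1, $Z(B)$ is a union of at most $(p+1)!\,(2^rK)^p$ narrow sets.

Order $F$, and map the simplex with vertex set $F$ continuously to $X$ as follows. Send the vertex $g$ to $g\xi$, and extend over each face by geodesic coning from its least vertex. The image of the $p$-face $B$ has all its carriers in $Z(B)$. The whole image has finitely many carriers, so lies in a finite subcomplex of $X$. This subcomplex has dimension less than $|I|$, so embeds in $\mathbb R^p$. By Gromov's theorem, some facet $o$ lies in $Z(B)$ for a proportion at least $\gamma_p$ of the $(p+1)$-element sets $B\subseteq F$.

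If $g\in U$, then $gB\not\subseteq F$ for a proportion at most $(p+1)\eta=\gamma_p/2$ of these sets. So $go\in Z(B)$ for a proportion at least $\gamma_p/2$ of them. Given a family $(g_j)$ in $U$, double counting now gives one $B$ such that $g_jo\in Z(B)$ for a proportion at least $\gamma_p/2$ of the indices. One of the narrow sets making up $Z(B)$ accounts for a proportion at least $\kappa$. ∎

**Lemma 9.** *There is a constant $M$ with the following property. Let $U$ be tame at $o$. Let $g_1,\dots,g_M$ be type-preserving, with all $g_j$ and $g_j^{-1}g_l$ in $U$, and suppose that the facets $g_jo$ are distinct. Then some $g_j^{-1}g_l$ is a translation at $o$.*

**Proof.** We shall discard indices several times. Each time, the number retained tends to infinity with $M$, at a rate depending only on $(W,I)$.

By tameness and (∗), after discarding and reordering we may assume that the facets $x_j=g_jo$ lie in an apartment and are monotone in each tree. Colour a pair $\{j,k\}$ by the set of $i$ with $d_i(x_j,x_k)\ne0$. By Ramsey's theorem we may assume that all pairs have the same colour. After renumbering, we have a long straight sequence $x_1,\dots,x_n$. For $1<j<n$ put
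$$y_j^-=g_j^{-1}x_{j-1},\qquad y_j^+=g_j^{-1}x_{j+1}.$$
Each triple $(y_j^-,o,y_j^+)$ is straight. From now on we keep these definitions when discarding indices.

By tameness and Lemma 7, we may assume that all the $y_j^+$ lie in one apartment $A$ containing $o$. Choose chambers $C_j\supseteq y_j^+$ of $A$. Only boundedly many chambers of $A$ contain $o$, so we may assume that $\mathrm{proj}_oC_j$ is one chamber $C$ for all $j$. An apartment containing $y_j^-$ and $C_j$ contains $y_j^+$, hence $o$, hence $C$. So $\rho=\rho_C$ maps every triple $(y_j^-,o,y_j^+)$ to a straight triple. We may assume that these images all have the same support $J$.

For $i\in J$, let $\beta_i(j)$ and $\varphi_i(j)$ be the edges of $T_i$ at $\pi_i\rho o$ leading towards $\pi_i\rho y_j^-$ and $\pi_i\rho y_j^+$ respectively. These two edges are different. Colour a pair $j<k$ by the set of $i\in J$ with $\varphi_i(j)=\beta_i(k)$, and take a monochromatic triple $j<k<l$. If its colour contained $i$, we would have
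$$\varphi_i(k)=\beta_i(l)=\varphi_i(j)=\beta_i(k),$$
which is impossible. So the colour is empty, and $(\rho y_l^-,\rho o,\rho y_j^+)$ is straight. By Lemma 2(a), so is $(y_l^-,o,y_j^+)$.

Put $t=g_j^{-1}g_l$, and consider the sequence
$$t^{-1}o,\quad y_l^-,\quad o,\quad y_j^+,\quad to.$$
Its first three terms are a translate of $(x_j,x_{l-1},x_l)$, and its last three are a translate of $(x_j,x_{j+1},x_l)$. By Lemma 2(b) it is straight, so $t$ is a translation at $o$. ∎

## §5. Groups acting on buildings have uniform exponential growth.

**Theorem 2.** *There are $\varepsilon>0$ and $N$, depending only on $(W,I)$, with the following property. If a group $\Gamma$ with finite generating set $S$ acts on a building of type $(W,I)$, then at least one of the following holds.*

1. *$\mathrm{Fol}(S)\ge\varepsilon$.*
2. *Two elements of $S^N$ freely generate a free semigroup.*
3. *A finite index subgroup of $\Gamma$ stabilizes a flat, and acts on it through a virtually abelian group.*

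*Thus either (3) holds, or $\omega(S)\ge\omega_0=\min(1+\varepsilon,2^{1/N})$. If the stabilizers of facets have order at most $\mu$, then (1) or (3) holds, with $\varepsilon$ depending also on $\mu$.*

**Remark.** Alternative (2) cannot be omitted in general: the lamplighter group is amenable and acts on a tree without satisfying (3). We do not claim that (2) holds whenever (3) fails.

**Corollary 1.** *Let $\Gamma$ be a finitely generated group acting on a building of type $(W,I)$, with finite stabilizers of facets. If $\Gamma$ is not virtually abelian, then $\omega(S)\ge\omega_0$ for every finite generating set $S$. If in addition the stabilizers have bounded order, then $\Gamma$ is uniformly non-amenable.*

**Proof.** In case (3), the kernel of the action on the flat fixes a facet and so is finite. A finitely generated group which is virtually abelian modulo a finite normal subgroup is virtually abelian. So (3) does not occur. ∎

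**Corollary 2.** *Let $G$ be a minimal Kac–Moody group over a finite field, with infinite Weyl group. There is $\omega_1>1$, depending only on its Coxeter system, such that every finite symmetric set $S\subseteq G$ containing $1$ either generates a virtually abelian group or has $\omega(S)\ge\omega_1$. In particular, $G$ has uniform exponential growth.*

**Proof.** The product of the two buildings of $G$ is a building of type $W\times W$, on which $G$ acts with finite stabilizers of facets [10]. So Corollary 1 applies to the subgroups of $G$. The group $G$ itself is finitely generated and has finite subgroups of unbounded order, so it is not virtually abelian. ∎

**Proof of Theorem 2.** Define the constants
$$\theta=\frac{\kappa}{K(2r)^r},\qquad R=\lceil M\theta^{-2}\rceil,\qquad q=e\cdot M!,$$
$$Q=2R+2qrM,\qquad L=2MQ^r,\qquad N=2\,|I|!\,L,\qquad \varepsilon=\eta/N.$$
Suppose that (1), (2) and (3) all fail.

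*Step 1: a base facet.* There is a finite set $F$ with $|gF\setminus F|<\varepsilon|F|$ for all $g\in S$. If $|F|\le p$, then $F$ is $S$-invariant, so $\Gamma$ is finite and (3) holds. Hence $|F|>p$. For $g\in S^N$ we have $|gF\setminus F|\le\eta|F|$. By Lemma 8, $S^N$ is tame at some facet $o$.

The type-preserving subgroup $\Gamma_0$ has index at most $|I|!$, so it is generated by $S_0=\Gamma_0\cap S^{2|I|!}$ [24]. Since $S_0^L\subseteq S^N$, the set $S_0^L$ is tame at $o$, and no two of its elements freely generate a free semigroup.

By the failure of (3) and Lemma 6, the $\Gamma_0$-orbit of $o$ is infinite, and so is the $\Gamma_0$-orbit of the hull of any line. In an infinite orbit, the elements of $S_0^k$ give at least $k$ different images of any given member. So Lemma 9 provides a translation at $o$ in $S_0^{2M}$.

We shall show that if $a\in S_0^n$ is a translation at $o$ and $Qn\le L$, then $S_0^{Qn}$ contains a translation at $o$ whose axis has greater width. Applying this $r$ times gives a line of width greater than $r$, which is the desired contradiction. Let $s$ be the width of the axis of $a$, and $P$ its hull. All elements to which we apply tameness or Lemmas 4 and 9 below lie in $S_0^{Qn}$.

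*Step 2: conjugates of $a$.* Choose $h_1,\dots,h_R\in S_0^R$ so that the sets $h_jP$ are distinct, and put $a_j=h_jah_j^{-1}$. The orbits of $a_j$ are unbounded, so the facets $a_jo,\dots,a_j^Mo$ are distinct. By Lemma 9, $a_j^k$ is a translation at $o$ for some $k$ with $0<|k|<M$. Hence $a_j^{M!}$ is a translation at $o$. Put $b_j=a_j^q$. By Lemma 3, the vector
$$v(o,b_jo)=v(o,b_j^{-1}o)$$
does not depend on $j$.

*Step 3: many conjugates share an axis.* By tameness and Lemma 7, for a proportion at least $\kappa/K$ of the indices the facets $b_jo$ form a narrow set in one apartment containing $o$. In that apartment, $d_i(o,b_jo)$ takes at most $r$ values as $j$ varies. At most two points of a segment in a tree are at a given distance from a given vertex. So these $b_jo$ take at most $(2r)^r$ values, and a proportion at least $\theta$ of all the indices give the same facet $b_jo$.

Repeating the argument for $b_j^{-1}o$ among those indices, we find $M$ indices, say $1,\dots,M$, for which both $b_jo$ and $b_j^{-1}o$ are independent of $j$. Lemma 4, applied to these elements and to their inverses, shows that $b_1,\dots,b_M$ have the same axis.

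*Step 4: a wider translation.* For $j\le M$ consider the line
$$\ell_j=(h_ja^{qk}o)_{k\in\mathbb Z}=(b_j^kh_jo)_{k\in\mathbb Z}.$$
It has width $s$ and hull $h_jP$, and it is parallel to the common axis of $b_1,\dots,b_M$. So the lines $\ell_j$ are pairwise parallel and have distinct hulls. By Lemma 5 we can choose successively $k_1,\dots,k_M\in\{0,\dots,rM\}$ so that the elements $g_j=h_ja^{qk_j}$ satisfy
$$\sigma(g_jo,g_lo)>s\qquad\text{for all } j\ne l.$$
By Lemma 9, some $t=g_j^{-1}g_l$ is a translation at $o$. It lies in $S_0^{Qn}$, and its axis has width $\sigma(o,to)>s$. This proves the first assertion, and the bound on $\omega(S)$ follows.

Finally, suppose that the stabilizers of facets have order at most $\mu$, and that (1) and (3) fail. Replace $R$ by $\lceil\mu M\theta^{-2}\rceil$, and change the later constants accordingly. The failure of (2) was used only at the end of Step 3. That step now gives $\mu M$ indices with the same facet $b_jo$. At most $\mu$ elements of $\Gamma$ send $o$ to that facet, so $M$ of these $b_j$ are equal, and in particular have the same axis. Step 4 then applies unchanged. ∎
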